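\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}_h}
\newcommand{\BB}{\mathbb{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Uniform gradient bounds and maximum-norm error estimates for finite element approximations of the $p$-Laplace system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove mesh-independent gradient estimates for Lagrange finite element approximations $u_h$ of the system $-\nabla\cdot(|\nabla u|^{p-2}\nabla u)=-\nabla\cdot F$ on a convex polytope in $\R^n$. They hold for every $p\in(1,\infty)$, every $n\ge2$ and every polynomial degree, on shape-regular, mildly graded triangulations, with no angle condition. A pointwise potential estimate, valid up to the boundary, gives a uniform Lipschitz bound for right-hand sides in the Lorentz space $L^{n,1}$. If $F$ is H\"older-continuous, then so is $\nabla u_h$ above the scale of the mesh. The nonlinear Ritz projection is stable in $W^{1,q}$ for $p\le q<\infty$. On quasi-uniform triangulations its norm on $W^{1,\infty}$ has the exact order $|\log h|^{1/(p-1)}$ when $p\ne2$, and for Lipschitz right-hand sides we obtain the first-order estimate $\||\nabla u|^\kappa\nabla(u-u_h)\|_{L^\infty(\Omega)}\le Ch$ with a fixed exponent $\kappa$.

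\smallskip\noindent
\emph{Keywords:} $p$-Laplace system; finite element methods; discrete $C^{1,\alpha}$ regularity; maximum-norm estimates.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open convex polytope, let $1<p<\infty$ and $N\ge1$, and let $u\in W^{1,p}_0(\Omega;\R^N)$ solve
\begin{equation}\label{eq:pde}
-\nabla\cdot(|\nabla u|^{p-2}\nabla u)=-\nabla\cdot F\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
We also write $f$ for $-\nabla\cdot F$. The gradient of $u$ is well understood. It is locally H\"older-continuous if $f=0$ \cite{Ura68,Uhl77,AF89}, it inherits higher integrability from $F$ \cite{Iwa83,DM93}, and it is bounded if $f\in L^{n,1}$ \cite{CM14,KM14}. It also satisfies pointwise estimates in terms of the mean oscillation of $F$ \cite{BCDKS18}.

To our knowledge, none of these gradient estimates is available for finite element approximations of \eqref{eq:pde} with $p\neq2$ on general meshes. The classical proofs differentiate the equation and test it with nonlinear functions of $\nabla u$, and neither operation is possible in a finite element space. The purpose of this paper is to prove discrete versions of these estimates and to derive from them an error estimate in the maximum norm.

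We first recall the earlier work. For the Laplacian, Rannacher and Scott \cite{RS82} showed that the Ritz projection is stable in $W^{1,\infty}$ on quasi-uniform triangulations of convex polygons. This was extended to convex polyhedra in \cite{GLRS09} and to mildly graded triangulations in \cite{DLSW12}; local estimates are given in \cite{SW95}. Dolzmann \cite{Dol99} treated linear systems in Campanato spaces. Diening, Rolfes and Salgado obtained a pointwise bound for the gradient of the Ritz projection \cite{DRS24}, and have recently studied which further regularity properties this projection preserves \cite{DRS26}. Both papers concern the Laplacian on quasi-uniform meshes of convex polytopes.

Maximum-norm estimates for quasilinear problems go back to \cite{FR78,DoR80}; see also \cite{Dem07}. They are obtained by linearising about a smooth solution at which the operator is uniformly elliptic. For \eqref{eq:pde} this fails wherever $\nabla u=0$, which happens at every interior extremum of a scalar solution and on every edge of $\Omega$. The error analysis of \eqref{eq:pde} has therefore been carried out in the quasi-norm of Barrett and Liu \cite{BL93}, in which first-order convergence is known \cite{EL05,DR07}.

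Pointwise information about discrete solutions of degenerate problems has relied on angle conditions, as in the convex hull property of \cite{DKrS13}. Building on \cite{AC86}, Diening, Scharle and S\"uli \cite{DSS21} proved uniform H\"older bounds for piecewise affine approximations of uniformly elliptic scalar equations on nonobtuse shape-regular triangulations. They name the $p$-Laplace system as the intended next step, with uniform $L^\infty$ bounds for $u_h$ as the goal.

Our results concern $\nabla u_h$, and require neither an angle condition nor piecewise affine elements. Theorem~\ref{thm:main} bounds $|\nabla u_h(x)|^{p-1}$ by a potential of the mean oscillation of $F$, truncated at the local mesh size $h(x)$. It yields
\begin{gather*}
\|\nabla u_h\|_{L^\infty(\Omega)}^{p-1}\le C\|f\|_{L^{n,1}(\Omega)},\\
\big||\nabla u_h|^{p-2}\nabla u_h(x)-|\nabla u_h|^{p-2}\nabla u_h(y)\big|\le C\,|F|_{C^\beta}\,(|x-y|+h(x))^\beta .
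\end{gather*}
Theorem~\ref{thm:CZ} gives $\|\nabla u_h\|_{L^q}\le C\|\nabla u\|_{L^q}$ for $p\le q<\infty$. Theorem~\ref{thm:log} shows that at $q=\infty$ exactly a factor $|\log h|^{1/(p-1)}$ is lost, so that the theorem of Rannacher and Scott is false for every $p\ne2$. Finally, by Theorem~\ref{thm:error}, the gradients converge uniformly on $\Omega$, and they converge with order $h$ on every compact subset of $\{x\in\overline\Omega:\nabla u(x)\neq0\}$. No assumption is made on the set where $\nabla u$ vanishes.

The proofs compare $u_h$, at each scale above the mesh size, with an exact $p$-harmonic map. This strategy comes from homogenisation \cite{AL87,AS16}. The treatment of the right-hand side draws on \cite{Iwa83,DKS12,BCDKS18}. Two further ingredients are needed. The first is a comparison estimate whose error is small relative to the \emph{oscillation} of $\nabla u_h$, uniformly in the degeneracy of the system; this is what allows graded meshes without a logarithmic loss. The second is a decay estimate for the gradient of a vector-valued $p$-harmonic map at the edges of a convex polytope, where barriers are not available.

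\section{Gradient regularity in the continuous case}

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. In this section the constants depend only on $n$, $N$, $p$ and $\Omega$. Mean values are denoted by $\fint$ or $\langle\cdot\rangle$. We set
\[
p'=\frac p{p-1},\qquad s=\max\{2,p'\},\qquad d=2\diam\Omega,\qquad \Omega_r(x)=\Omega\cap B_r(x),
\]
so that $|\Omega_r(x)|\sim r^n$ for $x\in\overline\Omega$ and $r\le d$.

The closed faces of $\Omega$ of dimension $n-1$ and $n-2$ are called facets and ridges, and $\Sigma$ is the union of the ridges. We fix $R_0>0$ so small that $\partial\Omega$ is a Lipschitz graph in balls of radius $R_0$, and that
\begin{equation}\label{eq:geom}
\dist(x,\Sigma)\lesssim r\quad\text{if $x\in\overline\Omega$, $r\le R_0$ and $B_r(x)$ meets two facets.}
\end{equation}

\subsection{Auxiliary results}

For $P\in\R^{N\times n}$ and $a,b,t\ge0$ let
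\[
A(P)=|P|^{p-2}P,\quad V(P)=|P|^{\frac{p-2}2}P,\quad
\varphi_a(t)=\int_0^t(a+\xi)^{p-2}\xi\,d\xi,\quad \psi_b(t)=(b+t)^{p'-2}t^2 .
\]
The function $\varphi_a$ is convex, $\varphi_a(2t)\lesssim\varphi_a(t)$, and its conjugate is comparable to $\psi_{a^{p-1}}$, uniformly in $a$. We use the following standard inequalities \cite{DE08,DK08}, valid for all $\varepsilon>0$:
\begin{gather}
\begin{split}
(A(P)-A(Q)):(P-Q)&\sim|V(P)-V(Q)|^2\sim\varphi_{|Q|}(|P-Q|)\\
&\sim\psi_{|A(Q)|}(|A(P)-A(Q)|),
\end{split}\label{eq:equiv}\\
tt'\le\varepsilon\varphi_a(t)+C_\varepsilon\psi_{a^{p-1}}(t'),\qquad
tt'\le C_\varepsilon\varphi_a(t)+\varepsilon\psi_{a^{p-1}}(t'),\label{eq:young}\\
\varphi_{|Q|}(t)\le C_\varepsilon\varphi_{|P|}(t)+\varepsilon|V(P)-V(Q)|^2 .\label{eq:shift}
\end{gather}
Since $1\le t\psi_b'(t)/\psi_b(t)\le s$, we also have
\begin{equation}\label{eq:scale}
\lambda^s\psi_b(t)\le\psi_b(\lambda t)\le\lambda\psi_b(t)\qquad(0\le\lambda\le1).
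\end{equation}

We call $v\in W^{1,p}(\Omega_R(x);\R^N)$ a \emph{local solution} in $\Omega_R(x)$ if $\nabla\cdot A(\nabla v)=0$ there and $v=0$ on $\partial\Omega\cap B_R(x)$. Two known results about such maps will be used.

\begin{theorem}\label{thm:known}
\emph{(a)} \cite[Theorem 6.4]{DSV09} There is an $\alpha_0>0$ such that, if $\nabla\cdot A(\nabla v)=0$ in a ball $B_R$, then for concentric balls $B_r\subset B_R$,
\[
\fint_{B_r}|V(\nabla v)-\langle V(\nabla v)\rangle_{B_r}|^2\lesssim\Big(\frac rR\Big)^{2\alpha_0}\fint_{B_R}|V(\nabla v)-\langle V(\nabla v)\rangle_{B_R}|^2 .
\]
\emph{(b)} \cite{BaL14,BDMS22} The gradient of a local solution in $\Omega_R(x)$ is bounded on $\Omega_r(x)$ for every $r<R$.
\end{theorem}

The odd reflection of a local solution in a facet is again $p$-harmonic. By (a), a local solution is therefore $C^1$ up to $\partial\Omega\setminus\Sigma$. By Schauder theory it is smooth there wherever its gradient is nonzero. The next computation is Uhlenbeck's \cite{Uhl77}.

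\begin{lemma}\label{lem:bochner}
Let $v\in C^2$ satisfy $\nabla v\ne0$ and $-\nabla\cdot A(\nabla v)=f$ with $f$ Lipschitz. Put $w=|\nabla v|^p$ and $G_{ij}=\delta_{ij}+(p-2)|\nabla v|^{-2}\partial_iv\cdot\partial_jv$. Then $G$ is uniformly elliptic, the divergence of $G\nabla w$ is locally bounded, and
\[
\nabla\cdot(G\nabla w)\ge c\,|\nabla v|^{p-2}|\nabla^2v|^2-p\,\nabla f:\nabla v .
\]
If $v$ is $C^2$ up to a facet with outer normal $\nu$ and vanishes on it, then $G\nabla w\cdot\nu=-p\,f\cdot\partial_\nu v$ there.
\end{lemma}

\begin{proof}
The eigenvalues of $G$ lie between $1$ and $p-1$. We have $(G\nabla w)_i=p\sum_j\partial_j(|\nabla v|^{p-2}\partial_iv)\cdot\partial_jv$. By the equation, the divergence of this field is
\[
p|\nabla v|^{p-2}\big(|\nabla^2v|^2+(p-2)|\nabla|\nabla v||^2\big)-p\,\nabla f:\nabla v ,
\]
which gives the inequality. On the facet the tangential derivatives of $v$ vanish. Hence $G\nabla w\cdot\nu=p\,\partial_\nu(A(\nabla v)\nu)\cdot\partial_\nu v$, and $\partial_\nu(A(\nabla v)\nu)=\nabla\cdot A(\nabla v)=-f$.
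\end{proof}

\subsection{H\"older continuity of the gradient up to the edges}

\begin{lemma}\label{lem:edge}
There are $\alpha_1>0$ and $\vartheta\in(0,1)$ such that every local solution $v$ in $\Omega_R(y)$, with $y\in\Sigma$ and $R\le R_0$, satisfies
\[
\sup_{\Omega_r(y)}|\nabla v|^p\lesssim\Big(\frac rR\Big)^{2\alpha_1}\fint_{\Omega_R(y)}|\nabla v|^p\qquad(r\le\vartheta R).
\]
\end{lemma}

\begin{proof}
STEP 1. Let $w=|\nabla v|^p$ and $w_\ell=\max\{w,\ell\}$ with $\ell>0$, and put $G=I$ where $\nabla v=0$. Let $\zeta\ge0$ be Lipschitz with compact support in $B_R(y)\setminus\Sigma$. Multiply the inequality of Lemma~\ref{lem:bochner} by $\gamma(w)\zeta$, where $\gamma\ge0$ is nondecreasing and vanishes near $0$, and let $\gamma$ tend to the indicator function of $(\ell,\infty)$. There is no boundary term, and we obtain
\begin{equation}\label{eq:sub}
\int_\Omega G\nabla w_\ell\cdot\nabla\zeta\le0 .
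\end{equation}
Since $\Sigma$ has codimension two, there are Lipschitz functions $0\le\chi_j\le1$, vanishing near $\Sigma$, with $\chi_j\to1$ a.e.\ and $\|\nabla\chi_j\|_{L^2}\to0$. Now let $\zeta\ge0$ have compact support in $B_R(y)$. By Theorem~\ref{thm:known}(b), $w$ is bounded on that support. Testing \eqref{eq:sub} with $w_\ell\zeta^2\chi_j^2$ shows that $\zeta\nabla w_\ell\in L^2(\Omega)$. Testing with $\zeta\chi_j$ then shows that \eqref{eq:sub} holds for this $\zeta$ as well.

After a bi-Lipschitz flattening of $\partial\Omega$ and an even reflection, $w_\ell$ is thus a subsolution of a uniformly elliptic equation. Let $M(r)=\sup_{\Omega_r(y)}w$. We apply the local maximum principle to $w_\ell$ and the weak Harnack inequality to $M(r)-w_\ell$ \cite[Chapter 4]{HL11}, and let $\ell\to0$. For some $\vartheta\in(0,1)$ and all $r<R$ this gives
\begin{equation}\label{eq:moser}
M(\vartheta R)\lesssim\fint_{\Omega_R(y)}w,\qquad
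\fint_{\Omega_{\vartheta r}(y)}(M(r)-w)\lesssim M(r)-M(\vartheta r).
\end{equation}

STEP 2. Let $\mathcal W$ be the wedge bounded by two facets through a ridge, translated so that $0$ lies on its edge. We claim that there is an $\varepsilon>0$ such that $\fint_{\mathcal W\cap B_1}|\nabla\tilde v|^p\le1-\varepsilon$ for every $p$-harmonic $\tilde v$ in $\mathcal W\cap B_1$ that vanishes on $\partial\mathcal W\cap B_1$ and satisfies $|\nabla\tilde v|\le1$.

Otherwise, by Theorem~\ref{thm:known}(a), a sequence of such maps converges uniformly and in $C^1_{\rm loc}$ to a $p$-harmonic map $\tilde v$ with $|\nabla\tilde v|\equiv1$. Then $\tilde v$ is harmonic, and $2|\nabla^2\tilde v|^2=\Delta|\nabla\tilde v|^2=0$. So $\tilde v$ is affine. It vanishes on two different hyperplanes and hence identically, which is a contradiction.

STEP 3. Choose a ridge containing $y$, and a ball about its barycentre that meets only the two facets through that ridge. A homothety with centre $y$ turns this into a ball $B_{cr}(y')\subset B_{\vartheta r}(y)$ with the same property. Step~2, applied in $B_{cr}(y')$ after rescaling, bounds the left-hand side of the second inequality in \eqref{eq:moser} from below by $c'M(r)$. Hence $M(\vartheta r)\le(1-c'')M(r)$. Iterating this and using the first inequality in \eqref{eq:moser} proves the lemma.
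\end{proof}

\begin{definition}
For $x\in\overline\Omega$ and $r\le d$, the space $\mathcal A(x,r)$ of \emph{admissible matrices} is $\R^{N\times n}$ if $B_r(x)$ meets no facet, $\{b\otimes\nu:b\in\R^N\}$ if it meets exactly one facet, with normal $\nu$, and $\{0\}$ otherwise. The \emph{excess} of a map $v$ is
\[
\Phi(v;x,r)=\min_{Q\in\mathcal A(x,r)}\fint_{\Omega_r(x)}|V(\nabla v)-V(Q)|^2 .
\]
\end{definition}

The map $V$ preserves $\mathcal A(x,r)$. For the minimiser $Q$, the matrix $V(Q)$ is therefore the orthogonal projection of $\langle V(\nabla v)\rangle_{\Omega_r(x)}$ onto $\mathcal A(x,r)$; in particular $|Q|^p\le\fint_{\Omega_r(x)}|\nabla v|^p$. If $B_r(y)\subset B_R(x)$, then $\mathcal A(x,R)\subset\mathcal A(y,r)$, so that
\begin{equation}\label{eq:mono}
\Phi(v;y,r)\lesssim(R/r)^n\,\Phi(v;x,R).
\end{equation}

\begin{theorem}\label{thm:cont}
There is an $\alpha\in(0,1)$ such that, for every $x\in\overline\Omega$, $R\le d$, every local solution $v$ in $\Omega_R(x)$, every $r\le R/2$ and every $Q\in\mathcal A(x,R)$,
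\begin{gather}
\Phi(v;x,r)+\Big(\osc_{\Omega_r(x)}V(\nabla v)\Big)^2\lesssim\Big(\frac rR\Big)^{2\alpha}\Phi(v;x,R),\label{eq:decay}\\
\sup_{\Omega_{R/2}(x)}|V(\nabla v)-V(Q)|^2\lesssim\fint_{\Omega_R(x)}|V(\nabla v)-V(Q)|^2 .\label{eq:sup}
\end{gather}
\end{theorem}

\begin{proof}
Let $\alpha=\min\{\alpha_0,\alpha_1,\frac12\}$. We first prove the bound for $\Phi(v;x,r)$. The radii split into three intervals, according as the ball meets no facet, one facet, or several. By \eqref{eq:mono} it suffices to treat $r$ and $R$ in the same interval, with $R\le R_0$ and $r/R$ small.

In the first interval the bound is Theorem~\ref{thm:known}(a). In the second, let $x'$ be the projection of $x$ onto the hyperplane of the facet. Then $B_r(x)\subset B_{2r}(x')\subset B_{R/2}(x')\subset B_R(x)$, and we apply Theorem~\ref{thm:known}(a) to the odd reflection of $v$ in $B_{R/2}(x')$. By symmetry, the mean of $V(\nabla v)$ over $B_{2r}(x')$ is admissible, and $|V(\nabla v)-V(Q)|$ is even for admissible $Q$. This gives the bound. In the third interval $\Phi$ is the mean of $|\nabla v|^p$. By \eqref{eq:geom} there is a $y\in\Sigma$ with $|x-y|\lesssim r$, and Lemma~\ref{lem:edge} applies in $\Omega_{R/2}(y)$.

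Now let $y\in\Omega_r(x)$ and $Q\in\mathcal A(x,2r)$. We apply the bound just proved at $y$ and sum the differences of the means of $V(\nabla v)$ over the sets $\Omega_{2^{-i}r}(y)$. For a.e.\ such $y$ this yields
\[
|V(\nabla v(y))-V(Q)|^2\lesssim\fint_{\Omega_{2r}(x)}|V(\nabla v)-V(Q)|^2 .
\]
With $2r=R$ this is \eqref{eq:sup}. With the minimising $Q$ it gives the rest of \eqref{eq:decay}.
\end{proof}

\section{Triangulations and the grading condition}

Let $\T$ be a conforming triangulation of $\Omega$ into closed simplices $T$ of diameter $h_T$. We always assume that it is \emph{shape-regular}: each $T$ contains a ball of radius $h_T/\Gamma$. For $x$ in the interior of $T$ we put $h(x)=h_T$.

\begin{definition}
Let $K\ge1$ and $\mu\ge0$. We call $\T$ \emph{$(K,\mu)$-graded} if
\begin{equation}\label{eq:graded}
h_T\le Kh_{T'}+\mu\dist(T,T')\qquad\text{for all }T,T'\in\T .
\end{equation}
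It is \emph{quasi-uniform} if this holds with $\mu=0$, and we then write $h=\max_Th_T$.
\end{definition}

We shall need $\mu$ to be small in terms of $\Gamma$, while $K$ is arbitrary. This holds if $h(x)$ is comparable to a function with a small Lipschitz constant, a condition of the type used in \cite{DLSW12}. It also holds for all algebraically graded families, that is, if $h(x)\sim\epsilon^{1-a}\max\{\dist(x,S),\epsilon\}^a$ for a closed set $S$, a fixed $a\in(0,1)$ and $\epsilon\to0$. Indeed, $\epsilon^{1-a}t^a\le C_\mu\epsilon+\mu t$ for every $\mu>0$.

Fix $k\ge1$. Let $X_h$ be the space of continuous $\R^N$-valued piecewise polynomials of degree at most $k$ that vanish on $\partial\Omega$. For $F\in L^{p'}(\Omega;\R^{N\times n})$, the approximate solution is the unique $u_h\in X_h$ with
\begin{equation}\label{eq:fem}
\int_\Omega A(\nabla u_h):\nabla\phi_h=\int_\Omega F:\nabla\phi_h\qquad\text{for all }\phi_h\in X_h .
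\end{equation}
The choice $F=A(\nabla u)$ defines the \emph{nonlinear Ritz projection} $R_hu=u_h$ of $u\in W^{1,p}_0(\Omega;\R^N)$. From now on constants may also depend on $k$ and $\Gamma$.

Let $S_T$ be the union of the elements that meet $T$. These elements have diameters comparable to $h_T$, and $\Omega_{ch_T}(x)\subset S_T$ for $x\in T$. The Scott--Zhang operator $\Pi$ \cite{SZ90} reproduces all continuous piecewise polynomials of degree $k$ and maps $W^{1,1}_0$ into $X_h$. The restriction $\Pi w|_T$ depends only on $w|_{S_T}$, and
\begin{equation}\label{eq:SZ}
\max_T|\nabla\Pi w|\lesssim\fint_{S_T}|\nabla w|,\qquad\text{hence}\qquad
\int_\Omega\varphi_a(|\nabla\Pi w|)\lesssim\int_\Omega\varphi_a(|\nabla w|)
\end{equation}
by Jensen's inequality. Equivalence of norms on polynomials, Jensen's inequality and \eqref{eq:equiv} likewise give, for every matrix $Q$,
\begin{equation}\label{eq:inverse}
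\max_T|V(\nabla u_h)-V(Q)|^2\lesssim\fint_T|V(\nabla u_h)-V(Q)|^2 .
\end{equation}
Finally, we recall the energy estimates \cite{BL93,EL05,DR07}
\begin{equation}\label{eq:cea}
\|V(\nabla u)-V(\nabla u_h)\|_{L^2}\lesssim\inf_{v_h\in X_h}\|V(\nabla u)-V(\nabla v_h)\|_{L^2}\lesssim\max_Th_T\,\|\nabla V(\nabla u)\|_{L^2},
\end{equation}
of which the second requires $V(\nabla u)\in W^{1,2}(\Omega)$.

\section{A comparison estimate for approximate solutions}

We now show that $u_h$ is close to a $p$-harmonic map on every ball that the mesh resolves. Errors near the boundary of the ball are controlled by selecting a layer that carries little energy, as in De Giorgi's slicing argument in $\Gamma$-convergence. As a result we need neither higher integrability of $\nabla u_h$ nor a nonlinear Caccioppoli inequality.

\begin{theorem}\label{thm:comp}
For every $\delta>0$ there is a $\mu_\delta>0$ with the following property. Let $x\in\overline\Omega$ and $R\le d$, and suppose that $h_T\le\mu_\delta R$ for all $T$ meeting $B_R(x)$. Write $\Omega_r=\Omega_r(x)$, and let $v\in u_h+W^{1,p}_0(\Omega_R;\R^N)$ be $p$-harmonic in $\Omega_R$. Then, for all $Q\in\mathcal A(x,R)$ and $F_0\in\R^{N\times n}$,
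\begin{align}
\int_{\Omega_R}|V(\nabla v)-V(Q)|^2&\le C\,W,\qquad\text{where }W:=\int_{\Omega_R}|V(\nabla u_h)-V(Q)|^2,\label{eq:comp1}\\
\int_{\Omega_{R/2}}|V(\nabla u_h)-V(\nabla v)|^2&\le\delta W+C_\delta\int_{\Omega_R}\psi_{|A(Q)|}(|F-F_0|).\label{eq:comp2}
\end{align}
The constant in \eqref{eq:comp1} does not depend on $k$ or $\Gamma$.
\end{theorem}

\begin{proof}
Write $\varphi=\varphi_{|Q|}$ and $\psi=\psi_{|A(Q)|}$, and extend $z=u_h-v$ by zero outside $\Omega_R$. Testing the equation for $v$ with $z$ gives
\[
\int_{\Omega_R}(A(\nabla v)-A(Q)):(\nabla v-Q)=\int_{\Omega_R}(A(\nabla v)-A(Q)):(\nabla u_h-Q).
\]
Together with \eqref{eq:equiv} and \eqref{eq:young} this proves \eqref{eq:comp1}. It follows that $\int\varphi(|\nabla z|)\lesssim W$.

Let $m$ be a large integer. The layers $\mathcal L=\Omega_{R-\tau}\setminus\Omega_{R-4\tau}$ with $\tau=4^{-i}R$, $i=2,\dots,m+1$, are disjoint. We choose one for which
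\begin{equation}\label{eq:layer}
\int_{\mathcal L}\psi(|A(\nabla u_h)-A(Q)|)+\psi(|A(\nabla v)-A(Q)|)\lesssim\frac Wm .
\end{equation}
Let $\eta$ be a radial cut-off function with $\eta=1$ on $B_{R-3\tau}$, $\eta=0$ outside $B_{R-2\tau}$ and $|\nabla\eta|\le1/\tau$. Since $z$ vanishes outside $B_R$, integration along radii and Jensen's inequality give $\int_{\mathcal L}\varphi(|z|/\tau)\lesssim W$. Put $\phi_h=\Pi(\eta z)\in X_h$. By \eqref{eq:SZ},
\begin{equation}\label{eq:test}
\int_{\mathcal L}\varphi(|z|/\tau)+\int_\Omega\varphi(|\nabla(\eta z)|)+\int_\Omega\varphi(|\nabla\phi_h|)\lesssim W .
\end{equation}
If $\mu_\delta$ is small compared with $4^{-m}$, then $\phi_h$ vanishes outside $B_{R-\tau}$, and $\eta z-\phi_h=\Pi v-v$ on $\Omega_{R-4\tau}$.

Test the equation for $v$ with $\eta z$ and \eqref{eq:fem} with $\phi_h$. Constant matrices integrate to zero against the gradients of both functions, so that
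\[
\int(A(\nabla u_h)-A(\nabla v)):\nabla(\eta z)=\int(A(\nabla u_h)-A(Q)):\nabla(\eta z-\phi_h)+\int(F-F_0):\nabla\phi_h .
\]
By \eqref{eq:equiv}, the left-hand side of \eqref{eq:comp2} is therefore at most a constant times $I+II+III$, where
\begin{gather*}
I=\int_{\mathcal L}|A(\nabla u_h)-A(\nabla v)|\frac{|z|}\tau+|A(\nabla u_h)-A(Q)|\,|\nabla(\eta z-\phi_h)|,\\
II=\int_{\Omega_R}|F-F_0|\,|\nabla\phi_h|,\qquad
III=\int_{\Omega_{R-4\tau}}|A(\nabla u_h)-A(Q)|\,|\nabla(v-\Pi v)| .
\end{gather*}
Young's inequality \eqref{eq:young}, with \eqref{eq:layer} and \eqref{eq:test}, gives for every $\varepsilon>0$
\begin{gather*}
I\le\varepsilon W+C_\varepsilon\frac Wm,\qquad
II\le\varepsilon W+C_\varepsilon\int_{\Omega_R}\psi(|F-F_0|),\\
III\le\varepsilon W+C_\varepsilon\int_{\Omega_{R-4\tau}}\varphi(|\nabla(v-\Pi v)|).
\end{gather*}

It remains to estimate the last integral. Let $y\in T\cap\Omega_{R-4\tau}$. As $\Pi$ reproduces affine maps, \eqref{eq:SZ} implies $|\nabla(v-\Pi v)(y)|\lesssim\sup_{S_T}|\nabla v-\nabla v(y)|$. The map $v$ is a local solution in $\Omega_\tau(y)$, and $Q\in\mathcal A(y,\tau)$. Hence \eqref{eq:decay} and \eqref{eq:comp1} give
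\[
\sup_{S_T}|V(\nabla v)-V(\nabla v(y))|^2\le C_m\,\mu_\delta^{2\alpha}R^{-n}W .
\]
We change the shift by \eqref{eq:shift} with $P=\nabla v(y)$ and find, for every $\varepsilon'>0$,
\[
\varphi(|\nabla(v-\Pi v)(y)|)\lesssim C_{\varepsilon'}C_m\,\mu_\delta^{2\alpha}R^{-n}W+\varepsilon'|V(\nabla v(y))-V(Q)|^2 .
\]
The integral of the right-hand side over $\Omega_{R-4\tau}$ is $\lesssim(C_{\varepsilon'}C_m\mu_\delta^{2\alpha}+\varepsilon')W$. Choosing $\varepsilon$, $m$, $\varepsilon'$ and $\mu_\delta$, in this order, we obtain \eqref{eq:comp2}.
\end{proof}

\section{Lipschitz and $C^{1,\alpha}$ estimates for approximate solutions}

We measure the data by the mean oscillation
\[
\omega_F(x,r)=\Big(\fint_{\Omega_r(x)}|F-\langle F\rangle_{\Omega_r(x)}|^s\Big)^{1/s}.
\]
Points at which $\nabla u_h$ is evaluated are understood to lie in the interior of an element. Constants may now depend on $K$ as well.

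\begin{theorem}\label{thm:main}
There exist $\beta_0=\beta_0(n,N,p,\Omega)\in(0,1)$ and $\mu_0=\mu_0(n,N,p,\Omega,k,\Gamma)>0$ such that the following holds for the solution $u_h$ of \eqref{eq:fem} on every $(K,\mu_0)$-graded triangulation.

\emph{(a)} If $F\in L^s(\Omega)$, then
\[
|\nabla u_h(x)|^{p-1}\lesssim\int_{h(x)}^d\omega_F(x,r)\,\frac{dr}r .
\]

\emph{(b)} If $f=-\nabla\cdot F\in L^{n,1}(\Omega)$, then $\|\nabla u_h\|_{L^\infty(\Omega)}^{p-1}\lesssim\|f\|_{L^{n,1}(\Omega)}$.

\emph{(c)} If $0<\beta<\beta_0$ and $F\in C^\beta(\overline\Omega)$, then
\[
|A(\nabla u_h(x))-A(\nabla u_h(y))|\le C_\beta\,|F|_{C^\beta(\overline\Omega)}\,(|x-y|+h(x))^\beta .
\]
\end{theorem}

The term $h(x)$ in (c) cannot be omitted, because $\nabla u_h$ jumps between elements. For $f\in L^q(\Omega)$ with $n<q<\infty$ one can take $F\in C^{1-n/q}(\overline\Omega)$, so that (c) applies.

Fix $x$. We write $\Phi(r)=\Phi(u_h;x,r)$ and denote the minimising matrix by $Q(r)$. To obtain a quantity that scales like $F$, we define $E(r)\ge0$ by
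\[
\psi_{|A(Q(r))|}(E(r))=\Phi(r).
\]
By \eqref{eq:equiv} and \eqref{eq:scale}, for any matrix $P$,
\begin{equation}\label{eq:VtoA}
|V(P)-V(Q(r))|^2\lesssim\Phi(r)\quad\Longrightarrow\quad|A(P)-A(Q(r))|\lesssim E(r).
\end{equation}

\begin{lemma}\label{lem:step}
Let $\beta_0=\alpha/s$. There are $\theta\in(0,\frac14]$ and $\mu_0>0$, independent of $K$, such that, if $R\le d$ and $h_T\le2\mu_0R$ for all $T$ meeting $B_R(x)$, then
\begin{gather}
\Phi(\theta R)\le\tfrac12\Phi(R)+C\fint_{\Omega_R(x)}\psi_{|A(Q(R))|}(|F|),\label{eq:step1}\\
E(\theta R)\le\theta^{\beta_0}E(R)+C\omega_F(x,R),\label{eq:step2}\\
|A(Q(\theta R))-A(Q(R))|\le C\big(E(R)+\omega_F(x,R)\big).\label{eq:step3}
\end{gather}
\end{lemma}

\begin{proof}
Write $Q=Q(R)$, $Q'=Q(\theta R)$, $b=|A(Q)|$, $b'=|A(Q')|$ and $\Psi=\fint_{\Omega_R}\psi_b(|F-F_0|)$. Numbered constants below depend only on $n$, $N$, $p$ and $\Omega$. We apply Theorem~\ref{thm:comp} with $\delta=\theta^{n+2\alpha}$ and put $\mu_0=\mu_\delta/2$. This gives
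\[
\fint_{\Omega_{\theta R}}|V(\nabla u_h)-V(\nabla v)|^2\le C_0\theta^{2\alpha}\Phi(R)+C_\theta\Psi .
\]
By \eqref{eq:comp1} and Theorem~\ref{thm:cont}, we have $\Phi(v;x,\theta R)\le C_0\theta^{2\alpha}\Phi(R)$, and $|V(\nabla v)-V(Q)|^2\le C_0\Phi(R)$ on $\Omega_{R/2}$. The triangle inequality yields
\begin{equation}\label{eq:raw}
\Phi(\theta R)\le C_1\theta^{2\alpha}\Phi(R)+C_\theta\Psi,\qquad
|V(Q')-V(Q)|^2\le C_1\Phi(R)+C_\theta\Psi .
\end{equation}
With $F_0=0$ this proves \eqref{eq:step1}, provided that $C_1\theta^{2\alpha}\le\frac12$.

Now let $F_0=\langle F\rangle_{\Omega_R}$ and $\omega=\omega_F(x,R)$. By \eqref{eq:scale} we have $\psi_b(t)\le(1+(t/\omega)^s)\psi_b(\omega)$ if $\omega>0$, and so in any case $\Psi\le2\psi_b(\omega)$. Again by \eqref{eq:scale}, there is a constant $K_\theta$ with $C_\theta\Psi\le\theta^{2\alpha}\psi_b(K_\theta\omega)$. For $t=E(R)+K_\theta\omega$, the inequalities \eqref{eq:raw} become
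\[
\Phi(\theta R)\le(C_1+1)\theta^{2\alpha}\psi_b(t),\qquad|V(Q')-V(Q)|^2\le(C_1+1)\psi_b(t).
\]
By \eqref{eq:equiv} and \eqref{eq:scale}, the second of these implies $|A(Q')-A(Q)|\le C_2t$, which is \eqref{eq:step3}. In particular $|b-b'|\le C_2t$. Thus $b+t$ and $b'+t$ are comparable independently of $\theta$, and hence so are $\psi_b(t)$ and $\psi_{b'}(t)$. The first inequality now reads
\[
\psi_{b'}(E(\theta R))\le C_3\theta^{2\alpha}\psi_{b'}(t).
\]
We fix $\theta$ so small that also $C_3\theta^\alpha\le1$. By \eqref{eq:scale} the right-hand side is then at most $\psi_{b'}(\theta^{\alpha/s}t)$, which proves \eqref{eq:step2}.
\end{proof}

Let $T_x$ be the element containing $x$. Choose $\Lambda\ge\max\{2,K/\mu_0\}$ so large that always $S_{T_x}\subset B_{\theta\Lambda h(x)}(x)$ and $\theta\Lambda\ge1$. Put $r_j=\theta^jd$, and let $J=J(x)$ be the first index with $r_J<\Lambda h(x)$. Then $h(x)\le r_J\le\Lambda h(x)$ and $S_{T_x}\subset B_{r_J}(x)$. By \eqref{eq:graded}, Lemma~\ref{lem:step} applies with $R=r_j$ for every $j<J$.

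A subscript $j$ will denote evaluation at the radius $r_j$. At the smallest radius, \eqref{eq:inverse} gives
\begin{equation}\label{eq:bottom}
\sup_{S_{T_x}}|V(\nabla u_h)-V(Q_J)|^2\lesssim\Phi_J .
\end{equation}
At the largest radius $Q_0=0$, and testing \eqref{eq:fem} with $u_h$ shows that, for every constant matrix $F_0$,
\begin{equation}\label{eq:top}
E_0^{p'}=\Phi_0=\fint_\Omega|\nabla u_h|^p\le\fint_\Omega|F-F_0|^{p'} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\omega_j=\omega_F(x,r_j)$. By \eqref{eq:top} we have $E_0\le\omega_0$, so \eqref{eq:step2} gives
\begin{equation}\label{eq:E}
E_j\lesssim\sum_{i\le j}\theta^{\beta_0(j-i)}\omega_i\qquad(j\le J).
\end{equation}
From \eqref{eq:bottom}, \eqref{eq:VtoA} and \eqref{eq:step3} we obtain
\begin{equation}\label{eq:tele}
|A(\nabla u_h(x))-A(Q_j)|\lesssim\sum_{i=j}^J(E_i+\omega_i)\qquad(j\le J).
\end{equation}

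(a) With $j=0$, these inequalities give $|\nabla u_h(x)|^{p-1}\lesssim\sum_{i\le J}\omega_i$. We have $\omega_0=\omega_F(x,r)$ for $r\in(d/2,d)$, and $\omega_i\lesssim\omega_F(x,r)$ for $r\in(r_i,2r_i)$ and $i\ge1$. These intervals are disjoint and lie in $(h(x),d)$, which proves (a).

(b) The solution $u_h$ depends only on $f$. We may therefore take for $F$ the gradient of the Newtonian potential of $f$, extended by zero. Then $\|\nabla F\|_{L^{n,1}(\R^n)}\lesssim\|f\|_{L^{n,1}(\Omega)}$, by the Calder\'on--Zygmund theorem and interpolation. Choose $t\in(1,n)$ with $nt/(n-t)\ge s$, and let $g$ be the decreasing rearrangement of $|\nabla F|$. The Sobolev--Poincar\'e inequality and Hardy's inequality for decreasing functions, which applies since $t<n$, give
\[
\int_0^d\omega_F(x,r)\frac{dr}r\lesssim\int_0^\infty\Big(\fint_0^{|B_r|}g^t\Big)^{1/t}dr\lesssim\int_0^\infty\xi^{1/n}g(\xi)\frac{d\xi}\xi=\|\nabla F\|_{L^{n,1}} .
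\]
Thus (b) follows from (a).

(c) We may assume that $|F|_{C^\beta}=1$. Then $\omega_j\lesssim r_j^\beta$, and since $\beta<\beta_0$, \eqref{eq:E} and \eqref{eq:tele} yield
\begin{equation}\label{eq:hold}
E_j+|A(\nabla u_h(x))-A(Q_j)|\lesssim r_j^\beta\qquad(j\le J(x)).
\end{equation}
Let $\varrho=|x-y|+h(x)+h(y)$; by \eqref{eq:graded}, $\varrho\lesssim|x-y|+h(x)$. Take the largest $j$ with $r_j\ge\Lambda\varrho$, or $j=0$ if there is none. Then $j\le\min\{J(x),J(y)\}$ and $r_j\lesssim\varrho$, and the set $\Omega_{r_j}(x)\cap\Omega_{r_j}(y)$ has measure $\sim r_j^n$. By Chebyshev's inequality it contains a point $y'$ such that $P=\nabla u_h(y')$ satisfies the hypothesis of \eqref{eq:VtoA} for both centres $x$ and $y$. By \eqref{eq:hold}, both $A(\nabla u_h(x))$ and $A(\nabla u_h(y))$ are then within $Cr_j^\beta$ of $A(P)$.
\end{proof}

\section{Stability of the nonlinear Ritz projection}

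\begin{theorem}\label{thm:CZ}
Let $\T$ be $(K,\mu_0)$-graded, let $p<q<\infty$, and let $\varpi$ be a weight in the Muckenhoupt class $A_{q/p}$. Then
\[
\int_\Omega|\nabla u_h|^q\,\varpi\le C\int_\Omega|F|^{\frac q{p-1}}\,\varpi ,
\]
where $C$ depends also on $q$ and $\varpi$. In particular, $\|\nabla R_hu\|_{L^q(\Omega)}\le C\|\nabla u\|_{L^q(\Omega)}$ for $p\le q<\infty$.
\end{theorem}

\begin{proof}
We follow the sharp maximal function method of \cite{Iwa83}. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, applied to functions extended by zero. We have $\psi_b(t)\le\varepsilon b^{p'}+C_\varepsilon t^{p'}$, and $|A(Q_j)|^{p'}=|Q_j|^p\lesssim\mathcal M(|\nabla u_h|^p)(x)$. Iterating \eqref{eq:step1} from \eqref{eq:top} therefore gives, for every $\varepsilon>0$,
\begin{equation}\label{eq:max}
\max_{j\le J}\Phi_j\le\varepsilon\,\mathcal M(|\nabla u_h|^p)(x)+C_\varepsilon\,\mathcal M(|F|^{p'})(x).
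\end{equation}
Let $g=V(\nabla u_h)$ and $g^\sharp(x)=\sup_{r\le d}\fint_{\Omega_r(x)}|g-\langle g\rangle_{\Omega_r(x)}|$. Then
\[
g^\sharp(x)^2+|\langle g\rangle_\Omega|^2\lesssim\max_{j\le J}\Phi_j .
\]
Here we use \eqref{eq:mono} for radii $r\ge ch(x)$ and \eqref{eq:bottom} for smaller radii.

The Fefferman--Stein inequality on John domains \cite{DRS10} states that $\|g-\langle g\rangle_\Omega\|_{L^t_\varpi(\Omega)}\lesssim\|g^\sharp\|_{L^t_\varpi(\Omega)}$ for $1<t<\infty$ and $\varpi\in A_t$. We apply it with $t=2q/p$. Since $\mathcal M$ is bounded on $L^{q/p}_\varpi$, \eqref{eq:max} yields
\[
\int_\Omega|\nabla u_h|^q\varpi\le C\varepsilon^{q/p}\int_\Omega|\nabla u_h|^q\varpi+C_\varepsilon\int_\Omega|F|^{\frac q{p-1}}\varpi .
\]
The first term on the right is finite and can be absorbed. For the last assertion take $F=A(\nabla u)$ and $\varpi=1$; the case $q=p$ is \eqref{eq:top}.
\end{proof}

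For $q>n$ this contains uniform bounds for $u_h$ in $C^{1-n/q}(\overline\Omega)$. At $q=\infty$ the nonlinear problem differs from the linear one.

\begin{theorem}\label{thm:log}
Let $p\ne2$. For quasi-uniform triangulations with $h$ sufficiently small,
\[
\sup_{0\ne u\in W^{1,\infty}_0(\Omega;\R^N)}\frac{\|\nabla R_hu\|_{L^\infty(\Omega)}}{\|\nabla u\|_{L^\infty(\Omega)}}\sim|\log h|^{\frac1{p-1}} .
\]
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:main}(a) with $F=A(\nabla u)$. For the lower bound we may take $N=1$, by using only the first component, and assume that $0\in\Omega$.

STEP 1. We construct a bounded $F$ with a large discrete gradient. Let $\ell(x)=\log(1/|x|)$ and $\bar u=\chi\,x_1\ell^{1/(p-1)}$, where $\chi\in C^\infty_0(\Omega\cap B_{1/3}(0))$ equals $1$ near $0$. Near the origin $\nabla\bar u=\ell^{1/(p-1)}(e_1+O(1/\ell))$, so $A(\nabla\bar u)=\ell e_1+O(1)$. The field
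\[
H=\ell e_1+\frac{x_1x}{(n-1)|x|^2}
\]
is divergence-free. Thus $\bar u$ solves \eqref{eq:pde} with $F=A(\nabla\bar u)-H\in L^\infty(\Omega)$. Let $\bar u_h$ be its approximation.

Since $\bar u\in W^{2,1}\cap W^{1,2p}$, interpolation gives $\|\nabla(\bar u-\Pi\bar u)\|_{L^p}\lesssim h^\gamma$ for some $\gamma>0$. By \eqref{eq:cea}, \eqref{eq:equiv} and H\"older's inequality, $\|V(\nabla\bar u)-V(\nabla\bar u_h)\|_{L^2}^2\lesssim h^\gamma$. On the ball $B_r(0)$ with $r^n=h^\gamma$ we deduce that $\fint_{B_r}|\nabla\bar u_h|^p\ge c|\log r|^{p'}-C$. Hence
\[
\|\nabla\bar u_h\|_{L^\infty}\gtrsim|\log h|^{1/(p-1)} .
\]

STEP 2. We show that $F$ is a weak-$*$ limit of fields $A(\nabla u^i)$, where $u^i\in W^{1,\infty}_0(\Omega)$ and $\|\nabla u^i\|_{L^\infty}\lesssim1$. By approximation it suffices to treat a field that equals a constant $F_0\ne0$ on a cube $D\subset\Omega$ and vanishes elsewhere, with $u^i$ supported in $D$.

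The number $c_p=(2^{p-1}-2)/3$ is nonzero because $p\ne2$. Choose $P$ with $c_pA(P)=F_0$. Let $z^i\ge0$ be a sawtooth function of $P\cdot x$, with period $1/i$ and minimum zero, whose gradient is $2P$ on one third of each period and $-P$ on the rest. The mean of $A(\nabla z^i)$ over a period is $c_pA(P)$. The functions $u^i=\min\{z^i,|P|\dist(\cdot,\R^n\setminus D)\}$ therefore have the required properties.

On a fixed triangulation the right-hand sides of \eqref{eq:fem} for the data $A(\nabla u^i)$ converge to that for $F$. Since $X_h$ is finite-dimensional and $A$ is strictly monotone, $R_hu^i\to\bar u_h$. Together with Step~1 this proves the lower bound.
\end{proof}

\section{A first-order error estimate in the maximum norm}

\begin{theorem}\label{thm:error}
There is a $\kappa=\kappa(n,N,p,\Omega)>0$ such that, for every Lipschitz function $f:\overline\Omega\to\R^N$ and every quasi-uniform triangulation,
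\[
\big\||\nabla u|^\kappa\,\nabla(u-u_h)\big\|_{L^\infty(\Omega)}\le Ch,\qquad
\|\nabla(u-u_h)\|_{L^\infty(\Omega)}\le Ch^{1/\kappa},
\]
where $C$ depends also on $\|f\|_{W^{1,\infty}(\Omega)}$.
\end{theorem}

We keep these hypotheses throughout the section and let all constants depend on $\|f\|_{W^{1,\infty}}$. Put $\sigma=\frac12\beta_0\min\{1,p'-1\}$. The inverse of $A$ is locally H\"older-continuous with exponent $\min\{1,p'-1\}$, so Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:discH}
|\nabla u_h(x)|\lesssim1,\qquad|\nabla u_h(x)-\nabla u_h(y)|\lesssim(|x-y|+h)^\sigma .
\end{equation}
Letting $h\to0$ along any quasi-uniform sequence and using the first inequality in \eqref{eq:cea}, we find that $\|\nabla u\|_{C^\sigma(\overline\Omega)}\lesssim1$. As $u$ vanishes on every facet, it follows that $\nabla u=0$ on $\Sigma$.

\begin{lemma}\label{lem:reg}
\emph{(a)} Let $x_0\in\overline\Omega$, $\lambda=|\nabla u(x_0)|>0$ and $\rho=c\lambda^{1/\sigma}$, with $c$ sufficiently small. Then $B_{2\rho}(x_0)$ meets at most one facet, $u$ is $C^2$ on the closure of $\Omega_\rho(x_0)$, and $|\nabla^2u|\lesssim\lambda/\rho+\lambda^{2-p}$ there.

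\emph{(b)} We have $\|\nabla V(\nabla u)\|_{L^2(\Omega)}\lesssim1$.
\end{lemma}

\begin{proof}
(a) The first claim follows from \eqref{eq:geom}, since $\lambda\lesssim\dist(x_0,\Sigma)^\sigma$. The map $\tilde u=u(x_0+\rho\,\cdot)/(\lambda\rho)$ solves the $p$-Laplace system in $B_2$, or in its intersection with a half-space. The right-hand side has $C^\sigma$-norm $\lesssim\rho\lambda^{1-p}$. Moreover, $\|\nabla\tilde u\|_{C^\sigma}\lesssim1$, and $\nabla\tilde u$ stays within $\frac14$ of a matrix of norm one.

The tangential difference quotients of $\tilde u$ thus solve uniformly elliptic linear systems with $C^\sigma$ coefficients. The Schauder estimates \cite[Chapter 5]{GM12} bound their gradients in $C^\sigma$, and the equation determines the second normal derivative. Hence the $C^{2,\sigma}$-norm of $\tilde u$ on the unit ball is $\lesssim1+\rho\lambda^{1-p}$. Scaling back proves (a).

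(b) Let $w=|\nabla u|^p$, and let $\gamma$ be a nondecreasing Lipschitz function with values in $[0,1]$ that vanishes near $0$. By (a), Lemma~\ref{lem:bochner} applies near the support of $\gamma(w)$, which avoids $\Sigma$. We multiply its inequality by $\gamma(w)$, integrate by parts and discard the term $\gamma'(w)G\nabla w\cdot\nabla w\ge0$. This gives
\[
\int_\Omega\gamma(w)|\nabla u|^{p-2}|\nabla^2u|^2\lesssim\|\nabla u\|_{L^\infty}\big(\|\nabla f\|_{L^1(\Omega)}+\|f\|_{L^1(\partial\Omega)}\big).
\]
The maps $(1-\ell/|V(\nabla u)|)_+V(\nabla u)$ are therefore bounded in $W^{1,2}(\Omega)$, and they converge to $V(\nabla u)$ as $\ell\to0$.
\end{proof}

We also need a local estimate of the type proved in \cite{SW95}, but for systems whose coefficients are H\"older-continuous only above the mesh scale. We derive it by the iteration used in \cite{AS16}. Write $B_r=B_r(x_0)$ and $\|v\|_r=(\fint_{B_r}|v|^2)^{1/2}$.

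\begin{lemma}\label{lem:linear}
Consider a quasi-uniform triangulation covering $B_\rho$. Let $e=u-u_h$, where $u\in W^{2,\infty}(B_\rho)$ and $u_h$ is a finite element function. Suppose that $\int\BB\nabla e:\nabla\phi_h=0$ for all finite element functions $\phi_h$ supported in $B_\rho$. Here $\BB(y)$ is a symmetric linear map on $\R^{N\times n}$ with eigenvalues in $[c_0,1/c_0]$, and
\[
|\BB(y)-\BB(x_0)|\le\varepsilon_0\Big(\frac{|y-x_0|+h}\rho\Big)^\sigma .
\]
If $\rho\ge Lh$, with $\varepsilon_0$ and $1/L$ sufficiently small in terms of $n,N,k,\Gamma,K,c_0,\sigma$, then
\[
|\nabla e(x_0)|\lesssim\|\nabla e\|_\rho+h\|\nabla^2u\|_{L^\infty(B_\rho)} .
\]
\end{lemma}

\begin{proof}
Put $\BB_0=\BB(x_0)$, $\epsilon=h\|\nabla^2u\|_{L^\infty(B_\rho)}$ and $g=\sup_{Lh\le r\le\rho}\|\nabla e\|_r$. Until the last line, constants do not depend on $L$ or $\varepsilon_0$.

STEP 1. Let $Lh\le r\le\rho$, and let a subscript $\tau$ denote mollification at the scale $\tau=\sqrt{hr}$. For $\phi\in W^{1,2}_0(B_{r/2})$ we have
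\[
\int\BB_0\nabla e_\tau:\nabla\phi=\int(\BB_0-\BB)\nabla e:\nabla\phi_\tau+\int\BB\nabla e:\nabla(\phi_\tau-\Pi\phi_\tau),
\]
and $\|\nabla(\phi_\tau-\Pi\phi_\tau)\|_{L^2}\lesssim(h/\tau)\|\nabla\phi\|_{L^2}$. Let $v$ solve $\nabla\cdot(\BB_0\nabla v)=0$ in $B_{r/2}$ with the boundary values of $e_\tau$, and take $\phi=e_\tau-v$. With Poincar\'e's inequality and the bound $\|e-e_\tau\|_{r/2}\lesssim\tau g$ we obtain
\[
r^{-1}\|e-v\|_{r/2}\lesssim\delta(r)\,g,\qquad\delta(r):=(h/r)^{1/2}+\varepsilon_0(r/\rho)^\sigma .
\]

STEP 2. Let $l_r$ be the affine map closest to $e$ in $L^2(B_r)$, and put $I(r)=r^{-1}\|e-l_r\|_r$. Taylor's theorem and the interior estimate for $\nabla^2(v-l_r)$, combined with Step~1, give
\[
I(\vartheta r)\le C\vartheta I(r)+C_\vartheta\,\delta(r)\,g\qquad(0<\vartheta\le\tfrac14).
\]
Fix $\vartheta$ with $C\vartheta\le\frac12$, and note that $|\nabla l_{\vartheta r}-\nabla l_r|\lesssim I(r)$. We sum over the radii $\vartheta^j\rho\ge Lh$. The sum of the numbers $\delta(\vartheta^j\rho)$ is $\lesssim L^{-1/2}+\varepsilon_0$, and $I(\rho)+|\nabla l_\rho|\lesssim\|\nabla e\|_\rho$. This bounds $I(r)+|\nabla l_r|$ at these radii, and therefore
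\begin{equation}\label{eq:flat}
r^{-1}\|e-\langle e\rangle_{B_r}\|_r\lesssim\|\nabla e\|_\rho+(L^{-1/2}+\varepsilon_0)\,g\qquad(Lh\le r\le\rho).
\end{equation}

STEP 3. Let $Lh\le r\le\rho/2$ and $\bar e=e-\langle e\rangle_{B_{2r}}$. Let $\eta$ be a cut-off function for $B_r$, supported in $B_{3r/2}$, with $|\nabla\eta|\lesssim1/r$. Testing with $\Pi(\eta\bar e)$ gives
\[
\int\BB\nabla e:\nabla(\eta\bar e)=\int\BB\nabla e:\nabla(1-\Pi)(\eta\bar e).
\]
On an element $T$, with $\eta_T$ a value of $\eta$ on $T$, we have
\[
(1-\Pi)(\eta\bar e)=\eta_T(1-\Pi)u+(1-\Pi)\big((\eta-\eta_T)\bar e\big).
\]
The gradient of the first term is $O(\epsilon)$. To the second we apply \eqref{eq:SZ}, using that $|\eta-\eta_T|\lesssim h/r$ on $S_T$. The result is
\[
\|\nabla e\|_r^2\lesssim g\,\big(L^{-1}g+r^{-1}\|\bar e\|_{2r}+\epsilon\big).
\]
For $r\ge\rho/2$ we simply have $\|\nabla e\|_r\lesssim\|\nabla e\|_\rho$. Inserting \eqref{eq:flat} and taking the supremum over $r$, we find that
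\[
g\lesssim\|\nabla e\|_\rho+\epsilon+(L^{-1/2}+\varepsilon_0)\,g .
\]
We now fix $L$ and $\varepsilon_0$ so that the last term can be absorbed. An inverse estimate for $\Pi u-u_h$ on the element containing $x_0$ gives $|\nabla e(x_0)|\lesssim\|\nabla e\|_{Lh}+\epsilon$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:error}]
Let $e=u-u_h$. By \eqref{eq:discH} we may assume that $h$ is small. Lemma~\ref{lem:reg}(b) and \eqref{eq:cea} give
\begin{equation}\label{eq:energy}
\|V(\nabla u)-V(\nabla u_h)\|_{L^2(\Omega)}\lesssim h .
\end{equation}
Both gradients are bounded, so \eqref{eq:equiv} implies $\int_\Omega|\nabla e|^m\lesssim h^2$ with $m=\max\{2,p\}$. Averaging over $\Omega_r(x)$ with $r=h^{1/n}$ and using \eqref{eq:discH}, we get
\begin{equation}\label{eq:unif}
\|\nabla e\|_{L^\infty(\Omega)}\lesssim r^\sigma+(h^2r^{-n})^{1/m}\lesssim h^\gamma,\qquad\gamma=\min\{\sigma/n,1/m\}.
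\end{equation}
This is the second assertion, for any $\kappa\ge1/\gamma$.

Now fix $x_0$ in the interior of an element, and let $\lambda=|\nabla u(x_0)|$ and $\rho=c\lambda^{1/\sigma}$. If $h>c_1\lambda^\kappa$, then $\lambda^\kappa|\nabla e(x_0)|\lesssim h$ because $\nabla e$ is bounded. So let $h\le c_1\lambda^\kappa$. If $\kappa\ge1/\gamma$ and $c_1$ is small in terms of $c$, then $\rho\ge Lh$, and $|\nabla e|\le\lambda/4$ by \eqref{eq:unif}.

If $B_\rho(x_0)$ meets a facet, we reflect the triangulation in it and extend $u$ and $u_h$ as odd functions. The identity
\[
\int(A(\nabla u)-A(\nabla u_h)):\nabla\phi_h=0
\]
then holds for all finite element functions supported in $B_\rho(x_0)$. Indeed, the even part of $\phi_h$ contributes nothing, and the odd part restricts to an element of $X_h$. The tangential derivatives of $u$ and $u_h$ vanish on the facet, so neither gradient jumps across it. Hence the H\"older bounds for $\nabla u$ and $\nabla u_h$, and the bound for $\nabla^2u$ from Lemma~\ref{lem:reg}(a), hold on the whole ball.

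For small $c$, both gradients lie within $\lambda/2$ of $\nabla u(x_0)$ on $B_\rho(x_0)$. The coefficient
\[
\BB=\lambda^{2-p}\int_0^1DA(\nabla u_h+t\nabla e)\,dt
\]
is therefore symmetric and uniformly elliptic, and $\BB\nabla e=\lambda^{2-p}(A(\nabla u)-A(\nabla u_h))$. By \eqref{eq:discH},
\[
|\BB(y)-\BB(x_0)|\lesssim\frac{(|y-x_0|+h)^\sigma}\lambda=c^\sigma\Big(\frac{|y-x_0|+h}\rho\Big)^\sigma .
\]
We fix $c$ so small that Lemma~\ref{lem:linear} applies. With \eqref{eq:energy}, \eqref{eq:equiv} and Lemma~\ref{lem:reg}(a) it gives
\[
|\nabla e(x_0)|\lesssim\big(\lambda^{\frac{2-p}2}\rho^{-\frac n2}+\lambda\rho^{-1}+\lambda^{2-p}\big)\,h .
\]
Since $\rho=c\lambda^{1/\sigma}$ and $\lambda\lesssim1$, the bracket is $\lesssim\lambda^{-\kappa}$ if $\kappa$ is large in terms of $n$, $p$ and $\sigma$. This proves the theorem.
\end{proof}

\begin{remark}
For $k=1$ the order $h$ is the best possible, because $\nabla u_h$ is piecewise constant. The weight cannot be dropped either. An unweighted bound of order $h$ along a sequence of meshes would give $\osc_T\nabla u\lesssim h$ for all $T$, and would thus force $\nabla u$ to be Lipschitz. For $N=1$, $p>2$ and $f=1$ this is impossible: near an interior maximum point $x_0$ we would have $A(\nabla u)=o(|x-x_0|)$, whereas the flux of $A(\nabla u)$ through $\partial B_r(x_0)$ is $-|B_r|$.
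\end{remark}

\section{Conclusions}

On convex polytopes, Lagrange finite element approximations of the $p$-Laplace system satisfy potential estimates, Lipschitz bounds, H\"older estimates for the gradient and Calder\'on--Zygmund estimates, uniformly in the mesh and up to the boundary. No discrete maximum principle is involved. These bounds lead to first-order convergence of the gradient in a weighted maximum norm, and they identify the exact failure of $W^{1,\infty}$-stability for $p\ne2$.

Several questions remain. We need the grading condition \eqref{eq:graded} with a small $\mu$, so our results do not cover all the shape-regular nonobtuse triangulations admitted in \cite{DSS21}. The exponents $\beta_0$ and $\kappa$ derive from the H\"older exponent for gradients of $p$-harmonic maps and are not explicit. We have not determined the optimal rate of convergence near the set $\{\nabla u=0\}$, nor that of $\|u-u_h\|_{L^\infty(\Omega)}$.

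\begin{thebibliography}{BCDKS18}
\small
\bibitem[AF89]{AF89} E.~Acerbi and N.~Fusco, Regularity for minimizers of non-quadratic functionals: the case $1<p<2$, \emph{J. Math. Anal. Appl.} 140 (1989).
\bibitem[AC86]{AC86} N.~Aguilera and L.~Caffarelli, Regularity results for discrete solutions of second order elliptic problems in the finite element method, \emph{Calcolo} 23 (1986).
\bibitem[AS16]{AS16} S.~Armstrong and C.~Smart, Quantitative stochastic homogenization of convex integral functionals, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem[AL87]{AL87} M.~Avellaneda and F.-H.~Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem[BaL14]{BaL14} A.~Banerjee and J.~Lewis, Gradient bounds for $p$-harmonic systems with vanishing Neumann (Dirichlet) data in a convex domain, \emph{Nonlinear Anal.} 100 (2014).
\bibitem[BL93]{BL93} J.~W.~Barrett and W.~B.~Liu, Finite element approximation of the $p$-Laplacian, \emph{Math. Comp.} 61 (1993).
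\bibitem[BDMS22]{BDMS22} V.~B\"ogelein, F.~Duzaar, P.~Marcellini and C.~Scheven, Boundary regularity for elliptic systems with $p,q$-growth, \emph{J. Math. Pures Appl.} 159 (2022).
\bibitem[BCDKS18]{BCDKS18} D.~Breit, A.~Cianchi, L.~Diening, T.~Kuusi and S.~Schwarzacher, Pointwise Calder\'on--Zygmund gradient estimates for the $p$-Laplace system, \emph{J. Math. Pures Appl.} 114 (2018).
\bibitem[CM14]{CM14} A.~Cianchi and V.~Maz'ya, Global boundedness of the gradient for a class of nonlinear elliptic systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem[Dem07]{Dem07} A.~Demlow, Sharply localized pointwise and $W^{-1}_\infty$ estimates for finite element methods for quasilinear problems, \emph{Math. Comp.} 76 (2007).
\bibitem[DLSW12]{DLSW12} A.~Demlow, D.~Leykekhman, A.~Schatz and L.~Wahlbin, Best approximation property in the $W^1_\infty$ norm for finite element methods on graded meshes, \emph{Math. Comp.} 81 (2012).
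\bibitem[DM93]{DM93} E.~DiBenedetto and J.~Manfredi, On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems, \emph{Amer. J. Math.} 115 (1993).
\bibitem[DE08]{DE08} L.~Diening and F.~Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth, \emph{Forum Math.} 20 (2008).
\bibitem[DKS12]{DKS12} L.~Diening, P.~Kaplick\'y and S.~Schwarzacher, BMO estimates for the $p$-Laplacian, \emph{Nonlinear Anal.} 75 (2012).
\bibitem[DK08]{DK08} L.~Diening and C.~Kreuzer, Linear convergence of an adaptive finite element method for the $p$-Laplacian equation, \emph{SIAM J. Numer. Anal.} 46 (2008).
\bibitem[DKrS13]{DKrS13} L.~Diening, C.~Kreuzer and S.~Schwarzacher, Convex hull property and maximum principle for finite element minimisers of general convex functionals, \emph{Numer. Math.} 124 (2013).
\bibitem[DRS24]{DRS24} L.~Diening, J.~Rolfes and A.~J.~Salgado, Pointwise gradient estimate of the Ritz projection, \emph{SIAM J. Numer. Anal.} 62 (2024).
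\bibitem[DRS26]{DRS26} L.~Diening, J.~Rolfes and A.~J.~Salgado, Regularity transfer for the Ritz projection, arXiv:2611.26099 (2026).
\bibitem[DR07]{DR07} L.~Diening and M.~R\r{u}\v{z}i\v{c}ka, Interpolation operators in Orlicz--Sobolev spaces, \emph{Numer. Math.} 107 (2007).
\bibitem[DRS10]{DRS10} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka and K.~Schumacher, A decomposition technique for John domains, \emph{Ann. Acad. Sci. Fenn. Math.} 35 (2010).
\bibitem[DSS21]{DSS21} L.~Diening, T.~Scharle and E.~S\"uli, Uniform H\"older-norm bounds for finite element approximations of second-order elliptic equations, \emph{IMA J. Numer. Anal.} 41 (2021); arXiv:2004.09341.
\bibitem[DSV09]{DSV09} L.~Diening, B.~Stroffolini and A.~Verde, Everywhere regularity of functionals with $\varphi$-growth, \emph{Manuscripta Math.} 129 (2009).
\bibitem[DoR80]{DoR80} M.~Dobrowolski and R.~Rannacher, Finite element methods for nonlinear elliptic systems of second order, \emph{Math. Nachr.} 94 (1980).
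\bibitem[Dol99]{Dol99} G.~Dolzmann, Optimal convergence for the finite element method in Campanato spaces, \emph{Math. Comp.} 68 (1999).
\bibitem[EL05]{EL05} C.~Ebmeyer and W.~B.~Liu, Quasi-norm interpolation error estimates for the piecewise linear finite element approximation of $p$-Laplacian problems, \emph{Numer. Math.} 100 (2005).
\bibitem[FR78]{FR78} J.~Frehse and R.~Rannacher, Asymptotic $L^\infty$-error estimates for linear finite element approximations of quasilinear boundary value problems, \emph{SIAM J. Numer. Anal.} 15 (1978).
\bibitem[GM12]{GM12} M.~Giaquinta and L.~Martinazzi, \emph{An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs}, 2nd ed., Edizioni della Normale, 2012.
\bibitem[GLRS09]{GLRS09} J.~Guzm\'an, D.~Leykekhman, J.~Rossmann and A.~Schatz, H\"older estimates for Green's functions on convex polyhedral domains and their applications to finite element methods, \emph{Numer. Math.} 112 (2009).
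\bibitem[HL11]{HL11} Q.~Han and F.-H.~Lin, \emph{Elliptic Partial Differential Equations}, 2nd ed., American Mathematical Society, 2011.
\bibitem[Iwa83]{Iwa83} T.~Iwaniec, Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators, \emph{Studia Math.} 75 (1983).
\bibitem[KM14]{KM14} T.~Kuusi and G.~Mingione, A nonlinear Stein theorem, \emph{Calc. Var. Partial Differential Equations} 51 (2014).
\bibitem[RS82]{RS82} R.~Rannacher and R.~Scott, Some optimal error estimates for piecewise linear finite element approximations, \emph{Math. Comp.} 38 (1982).
\bibitem[SW95]{SW95} A.~Schatz and L.~Wahlbin, Interior maximum-norm estimates for finite element methods, Part II, \emph{Math. Comp.} 64 (1995).
\bibitem[SZ90]{SZ90} L.~R.~Scott and S.~Zhang, Finite element interpolation of nonsmooth functions satisfying boundary conditions, \emph{Math. Comp.} 54 (1990).
\bibitem[Uhl77]{Uhl77} K.~Uhlenbeck, Regularity for a class of non-linear elliptic systems, \emph{Acta Math.} 138 (1977).
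\bibitem[Ura68]{Ura68} N.~N.~Ural'tseva, Degenerate quasilinear elliptic systems, \emph{Zap. Nauchn. Sem. LOMI} 7 (1968).
\end{thebibliography}

\end{document}
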